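\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\LL}{\mathcal L}
\newcommand{\ep}{\varepsilon}
\newcommand{\vs}{\varsigma}

\title{Random permutations in higher dimensions:\\ fluctuations of longest increasing subsequences at every scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

The law of the longest increasing subsequence of a random permutation is known exactly. Gessel \cite{G} wrote its generating function as a Toeplitz determinant, and Rains \cite{R} as an integral over the unitary group. Adler and van Moerbeke \cite{AvM} derived Painlev\'e equations for this integral, and for its orthogonal and symplectic companions, from the Toda and Toeplitz lattices. Exact formulas have also settled the behavior for large $n$. The length fluctuates on the scale $n^{1/6}$, with a Tracy--Widom limit \cite{BDJ}; that scale dictates how far the optimal subsequence wanders \cite{J}; and the whole field of lengths has a continuum limit \cite{DV}.

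The question makes sense in any dimension $d$. Take $d-1$ independent uniform permutations of $\{1,\dots,n\}$, and set
$$\Lambda_n=\mbox{size of the largest set on which all of them are increasing}.$$
Equivalently, $\Lambda_n$ is the size of the longest chain among $n$ uniform points of $[0,1]^d$, ordered coordinatewise. Then $\Lambda_n/n^{1/d}$ tends to a constant $c=c_d>0$ \cite{BW}. For $d\ge3$ no exact formula is known. We show that the structure found in the plane persists nevertheless: a single scale governs the problem, up to constants and for all $n$, and this scale grows steadily. The limit laws, however, are not those of random matrix theory.

{\sl Notation}: Throughout, $d\ge3$. The letter $C$ denotes constants depending only on $d$, and $\asymp$ means equality up to such factors. We fix
\begin{equation}\label{const}
B=3^{128},\qquad v=10^4\,d\,B\log 2B,\qquad \chi=\frac1{200\,v\log 2B}.
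\end{equation}
Thus $\chi$ is an absolute constant divided by $d$. We have not tried to optimize it.

\begin{theorem}\label{T1}
Let $s_n^2=\operatorname{Var}\Lambda_n$ and $\xi_n=(\Lambda_n-c\,n^{1/d})/s_n$. For all $N\ge n\ge C$ and all $\lambda\ge0$:
\begin{description}
\item[(i)] $c\,n^{1/d}-\EE\Lambda_n\asymp s_n$;
\item[(ii)] $s_N/s_n\ge C^{-1}(N/n)^{\chi/d}$;
\item[(iii)] $\PP(\xi_n\ge\lambda)\le Ce^{-\lambda/C}$ and $\PP(\xi_n\le-\lambda)\le C\exp(-\lambda^{d+2\chi}/C)$.
\end{description}
In particular the full sequence $\xi_n$ is tight, and each of its limit laws has variance $1$. None of them is Gaussian or an affine image of a Tracy--Widom law.
\end{theorem}

Now let $\Pi$ be a Poisson process of rate one in $\R^d$. Let $L(p,q)$ be the size of the longest chain of $\Pi$ between $p$ and $q$. Put
$$\one=(1,\dots,1),\qquad H=\one^\perp,\qquad \kappa=\frac c{2d},\qquad \sigma(T)^2=\operatorname{Var}L(0,T\one).$$

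\begin{theorem}[KPZ relation]\label{T2}
Let $T\ge C$ and $w=\sqrt{T\sigma(T)}$.
\begin{description}
\item[(i)] With probability at least $1-Ce^{-\lambda/C}$, every longest chain in $[0,T]^d$ stays within distance $\lambda w$ of the diagonal.
\item[(ii)] With probability at least $1/C$, none stays within distance $w/C$.
\end{description}
\end{theorem}

\begin{theorem}\label{T3}
For $x,y\in H$ and $s<t$, consider the fields
$$\frac{L(sT\one+wx,\;tT\one+wy)-cT(t-s)}{\sigma(T)},\qquad w=\sqrt{T\sigma(T)}.$$
Every sequence $T\to\infty$ has a subsequence along which they converge in law, uniformly on compact sets. Every limit $\LL(x,s;y,t)$ is continuous, and has the following properties.
\begin{description}
\item[(i)] $\LL(x,r;y,t)=\max_z[\LL(x,r;z,s)+\LL(z,s;y,t)]$ for $r<s<t$. The restrictions of $\LL$ to disjoint time intervals are independent.
\item[(ii)] The law of $\YY=\LL+\kappa|y-x|^2/(t-s)$ is invariant under translations and under the shears $(x,t)\mapsto(x+tu,t)$.
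\item[(iii)] For every $t>0$, $\LL(0,0;0,t)$ has negative mean and is positive with positive probability.
\end{description}
\end{theorem}

The upper bound $n^{1/(2d)}$ on the fluctuations is due to Bollob\'as and Brightwell \cite{BB}, up to logarithms, and to Talagrand \cite{T}. I know of no published proof that $s_n\to\infty$ when $d\ge3$. The closest earlier work is that of Basu, Sidoravicius and Sly \cite{BSS}. They prove concentration on the scale of the standard deviation, and analogues of Theorem \ref{T1}(i) and Theorem \ref{T2}, for rotationally invariant first passage percolation in the plane. Armstrong and Bou-Rabee \cite{AB} give fluctuation bounds for such models in $\R^d$. For lattice models in general dimension, the KPZ relation was obtained under unproved hypotheses by Chatterjee \cite{C}; see also \cite{AD,A}. We do not prove that the limits are unique, nor that $\log s_n/\log n$ converges.

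Several of our devices are borrowed. Record scales are used in \cite{BSS}, parallel tubes for lower tails in \cite{GH}, the count of disjoint geodesics in \cite{BHS}, local modification along a geodesic in \cite{BK}, and barriers in \cite{slow}.

\medskip
We now give an {\bf outline of the proof}. In Section 1 we define a scale $e(T)$, the loss suffered by chains confined to a tube. At a {\em record}, that is, a $T$ where $e(T)/T^\chi$ is as large as it has ever been, we obtain exponential tails on the scale $e(T)$. In Section 2 these tails give continuum limits, which we show to be random. The main difficulty is to prove that records are never far apart.

This is done in Section 3, by surgery on the longest chain. One surgery gains one unit $e(T)$, at a bounded price in log-probability, and leaves the chain unchanged outside a short time window. Surgeries can then be combined in two ways:
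$$\begin{array}{lcl}
\mbox{two cheap surgeries}&\Longrightarrow&\mbox{twice the gain},\\
\mbox{one expensive surgery, in one of $B$ windows}&\Longrightarrow&\mbox{price lowered by $\log B$}.
\end{array}$$
The second works because an expensive surgery can be recognized afterwards. Here the dimension enters: a chain of duration $KT$ has at most $K^{2d+1}$ possible pasts, so it accounts for only $O(d)$ units of information per scale. The outcome is a gain of order $K^{4\chi}e(T)$ with probability bounded below. This is incompatible with the absence of records between $T$ and $KT$.

\section{Chains in tubes and admissible scales}

\subsection{The scale $e(\ell)$}

Write $p=(x,t)$ for $x+t\one$, with {\em position} $p^\perp=x\in H$ and {\em time} $\tau(p)=t$. A chain from $p$ to $q$ is a totally ordered subset of $\Pi\cap[p,q]\setminus\{p\}$. Its {\em path} is the polygonal line through $p$, its points and $q$. The {\em excess} of an arc of the path is the number of points of the chain on it, not counting the initial point, minus $c$ times its duration. The largest excess is
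$$X(p,q)=L(p,q)-c\,\tau(q-p),$$
with $X=-\infty$ unless $p\le q$. We have $X(p,r)\ge X(p,q)+X(q,r)$, with equality if $q$ is on the path of a longest chain. By superadditivity, $\EE X\le0$ and $X(0,T\one)/T\to0$ in $L^1$.

The law of $\Pi$ is invariant under translations, under $p\mapsto-p$, and under the {\em boosts} $g_\beta=\operatorname{diag}(e^{\beta_i})$, $\beta\in H$. So $L(p,q)$ has the law of $L(0,G\one)$, where $G=G(q-p)$ is the geometric mean of the coordinates of $q-p$. For $|x|\le t/2$,
\begin{equation}\label{par}
G(x,t)=t-\frac{|x|^2}{2dt}+O\Bigl(\frac{|x|^3}{t^2}\Bigr).
\end{equation}

We use three standard facts about $\Pi$.
\begin{description}
\item[Harris \cite{LP}.] Increasing events are positively correlated. By Strassen's theorem, $\Pi$ in a bounded region can therefore be turned into $\Pi$ conditioned on an increasing event by randomly adding points. For a decreasing event one deletes points.
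\item[BK \cite{vdB}.] The probability that increasing events $A_1,\dots,A_k$ are witnessed by disjoint subsets of $\Pi$ is at most $\prod\PP(A_i)$.
\item[Mecke \cite{LP}.] Under the measure $\EE\sum_{g\subset\Pi,\ g\ \rm finite}$, the set $\Pi\setminus g$ is a Poisson process independent of $g$.
\end{description}

Let $L'$ be the size of the longest chain from $0$ to $\ell\one$ inside the tube $|z^\perp|\le\sqrt{\ell E}$. Define the {\em deficit} $D(\ell,E)=(c\ell-L')^+$. Its mean is continuous in $(\ell,E)$ and nonincreasing in $E$. So the equation
$$\EE D(\ell,e(\ell))=e(\ell)$$
defines a positive continuous function $e$, and $\EE D(\ell,E)\le E$ exactly when $E\ge e(\ell)$. Concatenating two tubes, or many small cubes along the diagonal, gives
\begin{equation}\label{sub}
e(\ell+\ell')\le e(\ell)+e(\ell'),\qquad e(\ell)\le c\ell,\qquad e(\ell)=o(\ell)\ \ (\ell\to\infty).
\end{equation}

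Call a pair $(T,E)$ {\em admissible} if
$$e(\ell)\le E_\ell:=E\,(\ell/T)^\chi\qquad\mbox{for all }0<\ell\le T.$$
Admissibility is preserved when $E$ increases. It passes to $(\ell,E_\ell)$ for $\ell\le T$ and, by (\ref{sub}), to $(AT,2AE)$ for $A\ge1$. We put $w=\sqrt{TE}$ and $w_\ell=\sqrt{\ell E_\ell}$.

\subsection{Tail estimates}

With $p,q$ ranging over the slab $0\le\tau\le T$, define
\begin{align*}
U^-&=\sup\{-X(p,q):\ |p^\perp|,|q^\perp|\le w,\ \tau(q-p)\ge T/4\},\\
U^+&=\sup\{X(p,q)+E|q^\perp-p^\perp|/w:\ \min(|p^\perp|,|q^\perp|)\le w\}.
\end{align*}
If $|p^\perp|,|q^\perp|\le w$, and $z$ is on the path of a longest chain from $p$ to $q$, then
\begin{equation}\label{conf}
E|z^\perp-p^\perp|/w\le 2U^+-X(p,q).
\end{equation}
We write $\|\cdot\|_{\psi_2}$ for the subgaussian norm.

\begin{proposition}\label{tails}
There is $\eta=\eta(d)>0$ such that, for admissible $(T,E)$:
\begin{description}
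\item[(i)] $\|D(T,\theta E)\|_{\psi_2}\le C_\theta E$ for each $\theta\in(0,1]$, and
$$\PP(X(0,T\one)\le-\lambda E)\le C\exp(-\lambda^{d+2\chi}/C);$$
\item[(ii)] if $1\le E\le\eta T$, then $\EE\exp(U^\pm/CE)\le2$.
\end{description}
\end{proposition}

\begin{proof}[Proof of (i)]
The number $A=\sup_{\ell\le T}\|D(\ell,E_\ell)\|_{\psi_2}/E_\ell$ is finite, because $D\le c\ell$. Fix $\ell\le T$, $R>0$ and $\ep<1/10$. We shall find a chain from $0$ to $\ell\one$, within $(R+C\sqrt\ep)w_\ell$ of the diagonal, whose deficit is at most
\begin{equation}\label{fan}
C\bigl((1+R)^2+\ep^{-1}\bigr)E_\ell+|Z|,\qquad
\|Z\|_{\psi_2}\le CAE_\ell\,\ep^{\chi+(d-3)/4}R^{-(d-1)/2}.
\end{equation}

Define $t_0$ by $t_0=C_1(1+R)w_{t_0}$, with $C_1$ large. If $t_0\ge\ell/4$, then $c\ell\le C(1+R)^2E_\ell$ and the empty chain will do. Otherwise $t_0\le C(1+R)^2E_\ell$. Choose $t_0<\dots<t_k=\ell-t_0$ with $t_{i+1}-t_i\asymp\ep\rho_i$, where $\rho_i=\min(t_i,\ell-t_i)$. Summing over dyadic ranges of $\rho_i$,
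$$\sum_iE_{\rho_i}\le CE_\ell/\ep,\qquad \sum_iE_{\rho_i}^2\le CE_\ell^2/\ep.$$

For $u\in H$ with $|u|\le R$, let $p_i=(w_{\rho_i}u,t_i)$. The line $0,p_0,\dots,p_k,\ell\one$ has slopes at most $1/10$, by the choice of $C_1$. By (\ref{par}), $\ell_i=G(p_{i+1}-p_i)$ is within $CR^2\ep E_{\rho_i}$ of $t_{i+1}-t_i$. A boost and a translation carry the tube for $(\ell_i,E_{\ell_i})$ into the box $[p_i,p_{i+1}]$. The image lies within $C\sqrt\ep\,w_{\rho_i}$ of the segment $p_ip_{i+1}$. Let $D_{i,u}$ be its deficit. Then
$$\EE D_{i,u}\le C\ep^\chi E_{\rho_i},\qquad \|D_{i,u}\|_{\psi_2}\le CA\ep^\chi E_{\rho_i}.$$

Take $N\ge(R/\sqrt\ep)^{d-1}/C$ values of $u$, at mutual distance at least $C\sqrt\ep$. All the tubes are then disjoint, so the $D_{i,u}$ are independent. The best of the $N$ concatenated chains is at least as good as their average. This gives (\ref{fan}), with $Z=N^{-1}\sum_{i,u}(D_{i,u}-\EE D_{i,u})$.

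With $R=1/2$ and $\ep$ a small constant, (\ref{fan}) gives $A\le C+A/2$. So $A\le C$. With $R=\sqrt\theta/2$ and $\ep$ small it gives the first assertion. With $R^2=1/\ep=\lambda$ it gives $\|Z\|_{\psi_2}\le CE\lambda^{-\chi-(d-2)/2}$, and so the second.
\end{proof}

\begin{proof}[Proof of (ii)]
For $U^-$ we use chaining. Let $\ell_k=2^{-k}T$, and let $k_*$ be the last $k$ with $w_{\ell_k}\le\ell_k/10$. Then $\ell_{k_*}\le CE$, and $k_*\ge6$ if $\eta$ is small. For $6\le k\le k_*$, attach to $p$ a point $p_k$ with
$$3\ell_k\le\tau(p_k-p)\le4\ell_k,\qquad|p_k^\perp-p^\perp|\le w_{\ell_k},$$
taken from a fixed net of at most $C^k$ points. Attach points $q_k$ to $q$ in the same way, backwards in time. Travel along
$$p\le p_{k_*}\le\dots\le p_6\le q_6\le\dots\le q_{k_*}\le q.$$
The first and last steps lose at most $CE$. By (i), (\ref{par}) and a union bound, with probability at least $1-Ce^{-\lambda}$, every possible step of each level $k$ loses at most $C(\lambda+k)2^{-k\chi}E$. Summing over $k$ proves the claim for $U^-$.

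For $U^+$, let $\Omega=\{0\le\tau(z)\le T,\ |z^\perp|\le4w\}$. For $p\le q$ in $\Omega$,
$$X(p,q)\le X(-T\one,2T\one)-X(-T\one,p)-X(q,2T\one).$$
Since $\EE X\le0$, the bound on $U^-$ for the pair $(3T,6E)$ gives
\begin{equation}\label{mean}
\EE\sup_{p,q\in\Omega}X(p,q)\le CE.
\end{equation}

Let $A$ be a large constant and $\Omega'=\{0\le\tau(z)\le T/A^2,\ |z^\perp|\le2w\}$. Let $\beta$ run over $\pm AE/w$ times an orthonormal basis of $H$. For small $\eta$, each $g_\beta\Omega'$ lies in a translate of $\Omega$. Moreover, for $z\ge0$,
$$\tau(g_\beta z)\le(1+|\beta|^2)\tau(z)+\beta\cdot z^\perp/d.$$
Applying (\ref{mean}) to each $g_\beta\Pi$, we find
$$\EE\sup_{p,q\in\Omega'}\Bigl[X(p,q)+\frac{AE}{Cw}|q^\perp-p^\perp|\Bigr]\le CE,$$
with $C$ independent of $A$. The supremum is nonnegative. By Markov's inequality, for large $A$, the hypothesis of Lemma \ref{peierls} in the Appendix holds in the slab $0\le\tau\le T/A^2$, with $\ell=T$ and $h=\sqrt A\,E$.

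Apply this to $(A^2T,2A^2E)$ in place of $(T,E)$. The lemma then bounds the pairs in $U^+$ with $|p^\perp|\le w$. The others are bounded by reversing time, which changes $X$ by at most $1\le E$.
\end{proof}

\section{Continuum limits along admissible scales}

In this section $(T,E)$ runs through a sequence of admissible pairs with $E\to\infty$ and $E/T\to0$. We measure time, position and excess in the units $T$, $w$ and $E$:
\begin{equation}\label{units}
\XX(x,s;y,t)=X\bigl((wx,sT),(wy,tT)\bigr)/E.
\end{equation}

\begin{proposition}\label{compact}
Along a subsequence, $\XX$ converges in law, uniformly on compact subsets of $\{s<t\}$. The limit $\LL$ is continuous and satisfies (i) and (ii) of Theorem \ref{T3}. All moments of $\XX(0,0;0,t)$ converge.
\end{proposition}

\begin{proof}
For fixed $t$, the pair $(tT,AE)$ is admissible for all large $A$. So Proposition \ref{tails} gives uniform exponential tails for $\sup|\XX|$ over any compact set. By (\ref{conf}), the paths of the corresponding longest chains stay in a bounded region, with high probability.

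Fix a bounded region and $\ep>0$. For small $\delta$, and then for large $T$, with probability at least $1-\ep$, all pairs of points of the region satisfy
\begin{align}
\XX(x,s;y,t)&\le\ep-|y-x|/\ep&&\mbox{if }0\le t-s\le\delta,\label{short}\\
\bigl|\XX(x,s;y,t)+\kappa|y-x|^2/(t-s)\bigr|&\le\ep&&\mbox{if }\delta/2\le t-s\le\delta.\label{mid}
\end{align}
Indeed, apply Proposition \ref{tails}(ii) to $(2\delta T,(2\delta)^\chi E)$, after each of $O(\delta^{-C})$ translations and boosts. The error is $O(\delta^\chi\log\delta^{-1})$, and the coefficient of $|y-x|$ is of order $\delta^{(\chi-1)/2}$. For (\ref{mid}), note that $L(p,q)-cG(q-p)$ is invariant in law under boosts. A boost of size $O(w/T)$ acts in our units as a shear, up to $o(1)$, so it can make any given pair nearly vertical. Now use (\ref{par}).

Take two nearby pairs $(p,q)$ and $(p',q')$ in a compact set. Cut the path of a longest chain from $p$ to $q$ at time distance $3\delta/4$ from each end, and reconnect it to $p'$ and $q'$. By (\ref{mid}), $\XX(p',q')\ge\XX(p,q)-5\ep$ if the pairs are close enough. This is asymptotic equicontinuity, so a subsequence converges to a continuous limit. Composition, independence and the symmetries pass to the limit.
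\end{proof}

Write $\YY_t=\LL(0,0;0,t)$.

\begin{proposition}\label{random}
Suppose also that $e(T)\ge\theta E$, for a fixed $\theta>0$. Then $\PP(\YY_t>0)>0$ and $\EE\YY_t<0$ for every $t>0$.
\end{proposition}

\begin{proof}
{\sl Step 1: $\YY$ is not identically zero.} Otherwise, by (\ref{short}) and strict convexity of $|x|^2$, the longest chains from $0$ to $T\one$ stay within $o(w)$ of the diagonal, in probability. Then $D(T,\theta E)/E\to0$ in probability, and in mean by Proposition \ref{tails}(i). This contradicts $\theta E\le e(T)\le\EE D(T,\theta E)$.

{\sl Step 2: $\PP(\YY_t>0)>0$.} Suppose that $\YY_{t_0}\le0$ almost surely. By invariance, continuity and composition, $\YY_{kt_0}\le0$ for all integers $k\ge1$. Then $\YY_t\le0$ for every $t$. For otherwise many consecutive intervals of duration $t$, followed by one of duration in $[t_0,2t_0]$, would make some $\YY_{kt_0}$ positive with positive probability. Hence
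\begin{equation}\label{wall}
\LL(x,s;y,t)\le-\kappa|y-x|^2/(t-s)\qquad\mbox{everywhere}.
\end{equation}
So $\LL(x,s;y,t)=0$ forces $y=x$, and $\LL(x,r;x,r')=0$ for all $s\le r<r'\le t$.

By Step 1, there are $t_1$ and a small ball such that, with positive probability, $\LL(x,0;x,t_1)<0$ for all $x$ in the ball. By independence, the probability that $\LL(x,s;x,s+k)=0$ for some $|x|\le1$, $|s|\le k$ therefore decays exponentially in $k$.

Fix a large $k$, and then a small $h'>0$. By the last remark, (\ref{wall}) and (\ref{short}), the hypothesis of Lemma \ref{peierls} holds in all of $\R^d$ for large $T$, with $\ell=kT$ and $h=h'E$. Its conclusion contradicts $X(0,t\one)/t\to0$.

{\sl Step 3: $\EE\YY_t<0$.} We know that $\EE\YY_t\le0$. Suppose equality holds, and take $t=1$ to simplify the notation. Superadditivity then gives $\LL(x,0;x,k)=\sum_{i<k}\LL(x,i;x,i+1)$ almost surely. Also
$$\LL(0,-1;0,k+1)\ge\LL(0,-1;x,0)+\LL(x,0;x,k)+\LL(x,k;0,k+1).$$
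So the centered random walk with steps $\LL(x,i;x,i+1)-\LL(0,i;0,i+1)$ is bounded above in probability. By the central limit theorem its steps vanish. But by (\ref{conf}), $\LL(x,0;x,1)$ and $\LL(0,0;0,1)$ become independent as $|x|\to\infty$. So $\YY_1$ is constant, contrary to Step 2.
\end{proof}

\section{Surgery on the longest chain}

Say that $(T,E)$ is {\em $\delta$-random} if, in the units (\ref{units}),
\begin{equation}\label{N}
\PP\bigl(\XX(0,0;0,1)\ge\delta\bigr)\ge\delta,\qquad
\PP\Bigl(\sup_{x\in Q,\,y\in Q'}\XX(x,0;y,1)\le-\delta\Bigr)\ge\delta,
\end{equation}
for all $Q,Q'\subset H$ of diameter at most $\delta$.

\begin{theorem}\label{growth}
For each $\delta>0$ there is $K=K(d,\delta)$ with the following property. If $1\le E\le\eta T/100$ and $(T,E)$ is $\delta$-random, then $(KT,K^\chi E)$ is not admissible.
\end{theorem}

The point is that $\chi$ does not depend on $\delta$. The proof occupies the rest of this section. Suppose that $(KT,K^\chi E)$ is admissible, with $K$ a large integer. We use the units (\ref{units}) throughout, and all estimates are uniform in $(T,E)$. Proposition \ref{tails} applies to any duration $t\in[1,K]$ and any unit of excess $E'\in[t^\chi,100t]$; the width is then $\sqrt{tE'}$. We may assume $\eta\le c$, so an arc of duration $t$ without points has excess at most $-t$.

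We break ties between chains of equal size by the sum of the times of their points. Optimal chains are then almost surely unique, and their sub-chains are optimal. Let $\gamma$ be the optimal chain from $(0,0)$ to $(0,K)$. A subscript $\le s$ means restriction to times at most $s$. Fix a partition of $H$ into cubes of diameter $\delta$, called {\em cells}.

\subsection{The chain has few possible pasts}

Let $\mathcal A$ be the event that:
\begin{itemize}
\item every arc of $\gamma$ has excess at least $-K^{2\chi}$, and $\gamma$ stays in $|x|\le K$;
\item for each integer $0\le i<K$ and all cells $Q,Q'$ meeting $|x|\le K$, there are fewer than $K$ disjoint chains of excess greater than $-\delta$ from $Q\times\{i\}$ to $Q'\times\{i+1\}$.
\end{itemize}
The first condition has probability $1-o(1)$, by Proposition \ref{tails}. By (\ref{N}) and the BK inequality, each instance of the second fails with probability at most $(1-\delta)^K$. So $\PP(\mathcal A)\to1$ as $K\to\infty$. Put $r_0=\lceil K^{1/2}\rceil$.

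\begin{lemma}\label{few}
Let $s,t$ be integers with $t-s\ge r_0$. Given $\Pi_{\le t}$, at most $K^{2d+1}$ values of $\gamma_{\le s}$ are possible on $\mathcal A$.
\end{lemma}

\begin{proof}
Only $0<s<t<K$ needs an argument. On $\mathcal A$, the chain has excess greater than $-\delta$ in some unit slab between $s$ and $t$, because $\delta r_0>K^{2\chi}$. Suppose two continuations of $\Pi_{\le t}$ give different values of $\gamma_{\le s}$. Then the two chains are disjoint during $(s,t]$, since a common point would force a common past. Sorting by slab and by pair of cells, we find at most $K\cdot(CK/\delta)^{2d-2}\cdot K$ values.
\end{proof}

\subsection{Regular windows}

Let $m$ be a large multiple of $4$, depending only on $d$ and $\delta$. Put
$$M=m^6,\qquad\vs=M^{2\chi},\qquad\mbox{so that }\vs^3\le m^{1/2}.$$
For $p\le q$, with $q-p=(x,t)$, consider the bounds
\begin{equation}\label{R}
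\begin{aligned}
\XX(p,q)&\le\vs-|x|/\sqrt{1+t},\\
\XX(p,q)&\ge-\vs\,(1+|x|^2/t)\qquad\mbox{if }t\ge\max(1,|x|).
\end{aligned}
\end{equation}
A time window $(s,s+M]$, with $s$ an integer, is {\em regular} if:
\begin{itemize}
\item the first and last points $a,b$ of $\gamma$ in the window lie in its first and last sixths;
\item every arc of $\gamma$ between $a$ and $b$ has excess at least $-3\vs$;
\item (\ref{R}) holds for all pairs in the window with one position within $M$ of $a^\perp$.
\end{itemize}
This depends only on $\gamma$ and $\Pi$ inside the window. It implies that
\begin{equation}\label{disp}
\mbox{an arc of duration $t$ between $a$ and $b$ moves by at most }4\vs\sqrt{1+t}.
\end{equation}

\begin{lemma}\label{often}
For $s$ uniform in $\{0,\dots,K-1\}$, the window is regular with probability at least $3/4-o(1)$.
\end{lemma}

\begin{proof}
Fix the residue of $s$ modulo $M$. This gives $k\sim K/M$ consecutive windows in $[0,K]$. Partition $H$ into cubes of diameter $w'=M^{(1+\chi)/2}$. For a window and a cube $Q$, let $\mathcal R$ be the event that (\ref{R}) holds for all pairs with one position within $2M$ of $Q$.

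Cover these pairs by $M^C$ boxes, each of dyadic duration $t'\asymp1+t$. Apply Proposition \ref{tails}(ii) with $E'=4t'^\chi$ for the upper bound, and with $E'\asymp t'^\chi+|x|^2/t'$ for the lower. Since $M^\chi\log M=o(\vs)$, we get $\PP(\mathcal R)\to1$ as $m\to\infty$.

Let $U^+$ refer to the window, centered in $Q$, with $E'=M^\chi$. Put $\Xi=U^+/M^\chi+\lambda1_{\mathcal R^c}$. For each $\lambda$, we have $\EE e^{\Xi/C}\le2$ once $m$ is large. Let $\Xi_i$ be its value for the $i$th window and the cube where $\gamma$ enters that window. Let $x_iM^\chi$ be the excess of $\gamma$ there, and $y_iw'$ the distance it moves. Then $x_i+y_i\le\Xi_i$.

The windows are independent. Summing exponential moments over all sequences of cubes gives
$$\sum_i(\Xi_i-y_i/2)\le Ck$$
with probability $1-o(1)$, where $C$ does not depend on $\lambda$. On $\mathcal A$ we have $\sum x_i\ge-k$. Hence $\sum\Xi_i\le Ck$ and $\sum|x_i|\le Ck$.

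For a large constant $\lambda$, at least $3k/4$ windows therefore satisfy $\mathcal R$ and carry excess at least $-\lambda M^\chi\ge-\vs$. In such a window, (\ref{R}) shows first that $\gamma$ exits near $Q$. It then shows that every arc has excess at least $-3\vs$, and that $\gamma$ stays within $M$ of $Q$. Arcs without points last at most $3\vs$. So the window is regular.
\end{proof}

\subsection{One surgery}

In a regular window, put the origin of time at the middle. Put the origin of $H$ at the point of a fixed unit lattice nearest to $\gamma$ at that time. Define a {\em box} and two {\em barriers}:
$$\mathcal B=\{|x|\le m^2,\ 0\le t\le m\},\qquad
\mathcal B_\pm=\{|x|\le m^3,\ m^4\le\pm t\le2m^4\}.$$

Let $\mathcal D$ be the event that every chain crossing a unit slab of a barrier, inside that barrier, has excess at most $-\delta$. It is decreasing. By (\ref{N}) and Harris, $\PP(\mathcal D)$ is bounded below in terms of $d$ and $\delta$.

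Let $\mathcal G$ be the event that, for all $|x|,|x'|\le m^{3/4}$, some chain in $\mathcal B$ from $(x,0)$ to $(x',m)$ has excess at least $\vs+1$. It is increasing, and
$$\PP(\mathcal G)\ge\delta^{m/2}/8.$$
To see this, ask for excess $\delta$ on each unit step from $(0,m/4)$ to $(0,3m/4)$. By the bound on $U^-$, each of the two remaining quarters loses at most $Cm^{1/2}$, with probability at least $1/2$. These events are independent. Finally, take $E'=m^\chi$. Outside an event of probability $\exp(-m^{5/4})$, we have $U^+\le m^{4/3}$ for all the boxes needed to cover $|x|\le m^{3/4}$. As in (\ref{conf}), this confines the chains to $\mathcal B$.

The {\em elementary surgery} does nothing if the window is not regular. Otherwise it has two steps, both using the couplings of Section 1.1.
\begin{enumerate}
\item Delete points of $\Pi\setminus\gamma$ in the barriers, so that the rest of $\Pi\setminus\gamma$ satisfies $\mathcal D$.
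\item Add points to $\Pi$ in $\mathcal B$, so that $\mathcal G$ holds.
\end{enumerate}

\begin{lemma}\label{local}
Let the window be regular, and let $\Pi$ be arbitrary outside it, subject to $\gamma$ being optimal. The new optimal chain $\gamma'$ has total excess greater than that of $\gamma$ by at least $1$. It agrees with $\gamma$ outside $|t|\le2m^4$.
\end{lemma}

\begin{proof}
No point of $\gamma$ is deleted, and its arc during $[0,m]$ has excess at most $\vs$. So the first claim follows from $\mathcal G$ and (\ref{disp}). In particular $\gamma'$ uses a new point. Let $z$ be the first point of its path in $\mathcal B$.

We claim that $\gamma'$ and $\gamma$ share a point during $[-2m^4,-m^4]$. Suppose not. Follow the path of $\gamma'$ backwards from $z$, until it reaches $|x|=m^3$ or $t=-2m^4$. Call that point $y$. Up to $z$, the chain $\gamma'$ uses only old points. If $|y^\perp|=m^3$, the arc from $y$ to $z$ has excess at most $-m/2$, by (\ref{R}). Otherwise the arc crosses $\mathcal B_-$ without using $\gamma$, and has excess at most $\vs-\delta m^4\le-m/2$.

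Let $f(p)=\XX(0,p)$ denote the largest excess from the starting point of $\gamma$ to $p$, in the old configuration. Let $g$ be the point of the path of $\gamma$ at time $-m^4$. By (\ref{R}) and (\ref{disp}),
$$f(y)\le f(b)-\XX(y,b)\le f(g)+C\vs^3,\qquad \XX(g,z)\ge-C\vs^3.$$
So $\gamma'$ reaches $z$ with excess at most $f(g)+C\vs^3-m/2$. On the other hand, we can follow $\gamma$ up to $g$, and then an old longest chain to $z$. No point of this route has been deleted, and its excess is at least $f(g)-C\vs^3$. This contradicts the optimality of $\gamma'$.

Before the shared point, the new configuration is a subset of the old one and still contains the points of $\gamma$. So $\gamma'=\gamma$ there. The same argument, with time reversed, applies to $\mathcal B_+$.
\end{proof}

By Lemma \ref{local}, elementary surgeries in disjoint windows do not interfere. If $h$ of them act on regular windows, the total excess increases by at least $h$.

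\subsection{Prices}

For integers $s\le t$, define the {\em data} $S_{s,t}=(\gamma_{\le s},\Pi_{\le t})$. On such pairs we use the reference measure
$$\int F\,d\mu=\EE\sum_{g\subset\Pi_{\le s},\ g\ \rm finite}F(g,\Pi_{\le t}).$$
From now on we work under $\PP_{\mathcal A}=\PP(\,\cdot\mid\mathcal A)$. The data have a density $\pi\le2$ with respect to $\mu$. We use the same letters $\pi,\mu$ for all $s,t$.

A {\em surgery} in the interval $(s,s+r]$ performs elementary surgeries in disjoint windows of that interval. It may use the data $S=S_{s+r,s+2r}$ and independent randomness. Let $S'$ be the resulting data. Let the {\em gain} $h$ be the number of regular windows treated. A random variable $\Gamma$, built from the same information, is a {\em price} if
\begin{equation}\label{price}
\int_{\pi>0}\EE\bigl[e^{-\Gamma}F(S')\bigm|S\bigr]\,d\mu\le\int F\,d\mu\qquad\mbox{for all }F\ge0.
\end{equation}
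In other words, the surgery weighted by $e^{-\Gamma}$ is a contraction of $L^1(\mu)$.

\begin{lemma}\label{prices}
\begin{description}
\item[(i)] Inequality (\ref{price}) remains true when $S$ is enlarged by increasing its two indices.
\item[(ii)] $\EE_{\mathcal A}[e^{-\Gamma}F(\Pi')]\le2\,\EE F(\Pi)$ for $F\ge0$. In particular $\EE_{\mathcal A}\Gamma\ge-\log2$.
\item[(iii)] $S'$ has a density $\pi'$, and the {\em canonical price} $\log(\pi'(S')/\pi(S))$ is a price. Its mean is at most that of $\Gamma$.
\item[(iv)] The elementary surgery has a constant price $\Gamma_0=\Gamma_0(d,\delta)$.
\end{description}
\end{lemma}

\begin{proof}
(i) Integrate $F$ first over the later points of $\Pi$, and sum it over the later points of $g$. The surgery does not touch these.

(ii) Enlarge $S$ to the full data. Use $\pi\le2$, and the fact that the set where $g$ is the optimal chain has $\mu$-measure one.

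(iii) The density exists by (\ref{price}). For the canonical price, the left side of (\ref{price}) equals $\EE_{\mathcal A}[F(S')/\pi'(S')]\le\int F\,d\mu$. For the comparison, put $F=\pi'$ in (\ref{price}) and use Jensen's inequality.

(iv) The barriers are determined by $g$. By Mecke's formula, the first step therefore multiplies $\mu$ by at most $1/\PP(\mathcal D)$. For the second step, forget the part of $g$ in $|t|\le2m^4$. Both before and after the step, that part is determined by $\Pi$ and the rest of $g$, by optimality. For a given position of $\mathcal B$, the step thus multiplies $\mu$ by at most $1/\PP(\mathcal G)$. Given $a$, there are at most $M^d$ positions. So $e^{\Gamma_0}=1+M^d/(\PP(\mathcal D)\PP(\mathcal G))$ will do.
\end{proof}

Next we show that an expensive surgery can be recognized. Consider a surgery in $(s,s+r]$, with its canonical price. It does not alter $S^-=S_{s-r,s}$, which is a function of $S$. Put
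$$Z=\log\frac{\pi(S)}{\pi(S^-)}.$$
With $v$ as in (\ref{const}), call data $S$ {\em anomalous} if $\pi'(S)>e^{2v}\pi(S^-)$.

\begin{lemma}\label{anom}
\begin{description}
\item[(i)] If $\Gamma>3v$ and $Z\ge-v$, then $S'$ is anomalous.
\item[(ii)] $\PP_{\mathcal A}(S\mbox{ is anomalous})\le\PP_{\mathcal A}(Z>v)+e^{-v}$.
\end{description}
\end{lemma}

\begin{proof}
For (i), $\pi'(S')=e^{\Gamma+Z}\pi(S^-)$. For (ii), anomalous data with $Z\le v$ satisfy $\pi\le e^{-v}\pi'$.
\end{proof}

\subsection{Proof of Theorem \ref{growth}}

Put $r_j=(2B)^jr_0$ and $h_0=K^{4\chi}$. Let $J$ be the last index with $r_J\le K^{3/4}$, so
$$J\sim\frac{\log K}{4\log2B}.$$
For every integer $s$ we construct a surgery of level $j$ in $(s,s+r_j]$, and give it its canonical price. At level $0$ it is the elementary surgery in $(s,s+M]$. Call an outcome
$$\begin{array}{ll}
\mbox{\em expensive}&\mbox{if }\Gamma>3v,\\
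\mbox{\em small}&\mbox{if }\Gamma\le3v\mbox{ and }1\le h\le h_0/2,\\
\mbox{\em large}&\mbox{if }\Gamma\le3v\mbox{ and }h>h_0/2.
\end{array}$$

{\sl Step 1: from level $j$ to level $j+1$.} The interval $(s,s+r_{j+1}]$ contains $B$ {\em children} of level $j$, starting at $s+2ir_j$ for $0\le i<B$. The data of each child end where the next child begins. Compute the outcomes $(S_i',h_i,\Gamma_i)$ of all children from the original configuration. Choose $i,i'$ independently and uniformly. There are three cases.
\begin{description}
\item[(a)] Outcome $i$ is expensive, $S_i'$ is anomalous, and no $S_k$ with $k<i$ is anomalous. Perform surgery $i$, and put $\Gamma=\Gamma_i-\log B+\log3$.
\item[(b)] $i\ne i'$, both outcomes are small, and $h_{i'}\ge h_i$. Perform both, and put $\Gamma=\Gamma_i+\Gamma_{i'}+\log3$.
\item[(c)] Otherwise perform surgery $i$, and put $\Gamma=\Gamma_i+\log3$.
\end{description}

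This $\Gamma$ is a price. Indeed, let $W_i$ be the contraction belonging to child $i$. Performing two surgeries amounts to composing their contractions, the later one first, since the later one does not alter the data of the earlier. Call the result $W_{ii'}$. Let $\mathcal E_i$ be the set of data whose first anomalous child is $i$. The new weighted surgery, applied to $F\ge0$, is at most
$$\frac13\Bigl(\sum_iW_i(F1_{\mathcal E_i})+\frac1{B^2}\sum_{i\ne i'}W_{ii'}F+\frac1B\sum_iW_iF\Bigr).$$
The sets $\mathcal E_i$ are disjoint, so its integral is at most $\int F\,d\mu$. We now replace $\Gamma$ by the canonical price.

{\sl Step 2: the information per level is bounded.} Let $s_J$ be uniform in $\{0,\dots,K-1\}$. Let $s_j$ be the start of a uniformly chosen child of the interval at $s_{j+1}$. Below, quantities of level $j$ refer to the interval at $s_j$. Note that $0\le s_j<2K$, and that each value has probability at most $1/K$.

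Put $\mathsf H(s,t)=-\EE_{\mathcal A}\log\pi(S_{s,t})$. By Lemma \ref{few} and Jensen's inequality,
$$-\log2\le\mathsf H(s,t)\le(2d+1)\log K\qquad\mbox{for }t-s\ge r_0.$$
For an interval $(s,s+r]$, write $Z=Z'-Z''$, where
$$Z'=\log\frac{\pi(S_{s-r,s+2r})}{\pi(S_{s-r,s})},\qquad
Z''=\log\frac{\pi(S_{s-r,s+2r})}{\pi(S_{s+r,s+2r})}.$$
Here $Z''\ge0$ and $\EE_{\mathcal A}e^{-Z'}\le1$. The same inequality shows that $\mathsf H$ is nonincreasing in $t$. We get
$$\EE_{\mathcal A}|Z|\le2+\bigl[\mathsf H(s-r,s)+\mathsf H(s+r,s+2r)-2\mathsf H(s-r,s+2r)\bigr],$$
and the bracket is nonnegative. The function $\bar{\mathsf H}(r)=K^{-1}\sum_{0\le s<2K}\mathsf H(s,s+r)$ is nonincreasing. Averaging over $s_j$,
$$\EE_{\mathcal A}|Z_j|\le2+2\bar{\mathsf H}(r_j)-2\bar{\mathsf H}(3r_j)+o(1).$$
Since $3r_j\le r_{j+1}$, the sum over $j$ telescopes. For large $K$,
\begin{equation}\label{budget}
\frac1J\sum_{j<J}\EE_{\mathcal A}|Z_j|\le2+16(2d+1)\log2B+o(1)\le40\,d\log2B.
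\end{equation}

{\sl Step 3: at some level the outcome is large with probability more than $1/4$.} Suppose not. By Lemma \ref{often}, $h\ge1$ with probability at least $1/2$ at level $0$. The same holds at every level, because surgery $i$ is always performed. Let $x_j$ and $y_j$ be the probabilities of an expensive and of a small outcome. Then $x_j+y_j\ge1/4$, so $x_j+y_j^2/2\ge1/32$.

By Lemma \ref{anom}, case (a) has probability at least
$$x_j-(B+1)\EE_{\mathcal A}|Z_j|/v-Be^{-v}.$$
By symmetry and the Cauchy--Schwarz inequality, case (b) has probability at least $y_j^2/2-1/B$. By (\ref{budget}) and (\ref{const}), the probability of (a) or (b), averaged over $j<J$, is at least $1/64$.

Consider the potential
$$V_j=\EE_{\mathcal A}\bigl[\,5v\log\max(h,1)-\Gamma\,\bigr]\qquad\mbox{at level }j.$$
Compared with child $i$, the bracket loses $\log3$ in every case. It gains $\log B$ in case (a). It gains at least $5v\log2-3v\ge\log B$ in case (b). Passing to the canonical price does not lower the mean. Therefore
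$$V_J\ge V_0+J\Bigl(\frac{\log B}{64}-\log3\Bigr)\ge-\Gamma_0+J.$$
But $h\le h_0$ always. So Lemma \ref{prices}(ii) gives
$$V_J\le5v\log h_0+\log2=\frac{\log K}{10\log2B}+\log2.$$
These bounds are incompatible for large $K$.

{\sl Step 4.} A large outcome raises the total excess to at least $h_0/2-K^{2\chi}\ge K^{3\chi}$. By Step 3 and Lemma \ref{prices}(ii),
$$\PP\bigl(\XX(0,0;0,K)\ge K^{3\chi}\bigr)\ge e^{-3v}/8.$$
By Proposition \ref{tails}(ii), the left side is at most $2\exp(-K^{2\chi}/C)$. This contradiction proves Theorem \ref{growth}.\qed

\section{Proof of Theorems \ref{T1}, \ref{T2} and \ref{T3}}

Put
$$\bar e(T)=T^\chi\max_{0<\ell\le T}e(\ell)/\ell^\chi.$$
Then $(T,\bar e(T))$ is admissible. Call $T$ a {\em record} if $\bar e(T)=e(T)$. The three theorems rest on the following statement.

\begin{proposition}\label{all}
$e(T)\le\bar e(T)\le Ce(T)$ for all $T\ge1$.
\end{proposition}

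\begin{proof}
First, there are arbitrarily large records. Otherwise $e(\ell)\le A\ell^\chi$ for all $\ell$. Fix $T$ so large that $E=AT^\chi$ lies in $[1,\eta T/100]$. A fixed box contains a long chain with positive probability, and a fixed bounded region is empty with positive probability. So $(T,E)$ is $\delta$-random for some $\delta$. As every $(KT,K^\chi E)$ is admissible, this contradicts Theorem \ref{growth}.

Next, suppose there are records $T_j\to\infty$ and numbers $K_j\to\infty$ with no record in $(T_j,K_jT_j)$. With $E_j=e(T_j)$, the pair $(KT_j,K^\chi E_j)$ is then admissible for $K\le K_j$. Also $E_j\to\infty$ and $E_j/T_j\to0$. By Propositions \ref{compact} and \ref{random}, a subsequence has a limit in which $\YY_1$ takes both signs.

It follows that these pairs $(T_j,E_j)$ are eventually $\delta$-random, for one fixed $\delta$. Indeed, the first condition in (\ref{N}) is immediate. For $Q,Q'$ at bounded distance, the second follows from $\LL\le\YY$, invariance and continuity. For distant $Q,Q'$ it follows from the bound on $U^+$. This again contradicts Theorem \ref{growth}.

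So for each $T\ge1$ there is a record $T'$ with $2^{1/\chi}T\le T'\le CT$. By (\ref{sub}),
$$2\bar e(T)\le e(T')\le Ce(T)+\bar e(T).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
By Proposition \ref{all}, Section 2 applies to $(T,\bar e(T))$ along every sequence $T\to\infty$. Moments converge, and in every limit $\YY_1$ has positive variance and negative mean. Hence, for all large $T$,
\begin{equation}\label{equiv}
\sigma(T)\asymp\bar e(T)\asymp cT-\EE L(0,T\one).
\end{equation}
Passing from the unit $\bar e(T)$ to $\sigma(T)$ is thus a bounded change of scale, which preserves $\kappa$. The theorem now follows from Propositions \ref{compact} and \ref{random}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Part (i) follows from (\ref{conf}), (\ref{equiv}) and Proposition \ref{tails}. Suppose (ii) fails. Then, along some sequence, a longest chain stays within $o(w)$ of the diagonal with probability tending to one. In a limit,
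$$\YY_1=\sum_{i=0}^{k-1}\LL\bigl(0,i/k;\,0,(i+1)/k\bigr)\qquad\mbox{for every }k.$$
The summands are independent and have exponential tails on the scale $k^{-\chi}$. So the largest of them in absolute value tends to zero in probability, and $\YY_1$ is Gaussian. As it is not constant, this contradicts the lower tail in Proposition \ref{tails}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Build all the $\Lambda_k$ from one sequence of uniform points. Let $\nu$ be an independent Poisson variable of mean $n$, and let $T=n^{1/d}$. Then $\Lambda_\nu$ has the law of $L(0,T\one)$. Since $\Lambda_k$ is nondecreasing and $n$ is a median of $\nu$, each tail of $\Lambda_n$ is at most twice the corresponding tail of $\Lambda_\nu$.

If $\Lambda_k\ne\Lambda_{k-1}$, the $k$th point belongs to every longest chain. By exchangeability this has probability at most $\EE\Lambda_k/k\le Ck^{1/d-1}$. Since $|\nu-n|$ is of order $\sqrt n$ and $d\ge3$, we get $\PP(\Lambda_\nu\ne\Lambda_n)\to0$. Together with the tail bounds, this gives
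$$s_n\sim\sigma(T),\qquad\EE\Lambda_n-\EE\Lambda_\nu=o(\sigma(T)).$$

Now (i) is (\ref{equiv}), and (iii) is Proposition \ref{tails}. Part (ii) holds because $\bar e(T)/T^\chi$ is nondecreasing. Finally, the two tails of a Tracy--Widom law have exponents $3$ and $3/2$ \cite{RRV}, and those of a Gaussian have exponent $2$. All of these are less than $d+2\chi$.
\end{proof}

\section{Appendix: A Peierls estimate}

Let $\ell,w>0$ and $h\ge1$, and put $\|z\|=\max(|\tau(z)|/\ell,\,|z^\perp|/w)$. Let $\Sigma$ be a time slab, or all of $\R^d$. Call a pair $p\le q$ in $\Sigma$ {\em bad} if
$$\|q-p\|\le1\mbox{ and }X(p,q)\ge h,\qquad\mbox{or}\qquad\|q-p\|=1\mbox{ and }X(p,q)\ge-h.$$

\begin{lemma}\label{peierls}
There is $\ep_0=\ep_0(d)>0$ with the following property. Suppose that, for every unit ball $Q$ of this norm, a bad pair starts in $Q$ with probability at most $\ep_0$. Then, for $\lambda\ge0$,
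$$\PP\Bigl(\sup_{p\in Q\cap\Sigma,\ q\in\Sigma}\bigl[X(p,q)+\tfrac h2\|q-p\|\bigr]>\lambda h\Bigr)\le Ce^{-\lambda}.$$
\end{lemma}

\begin{proof}
Follow the path of a longest chain from $p$ to $q$. Cut it as soon as the current piece has norm $1$ or excess at least $h$. Each piece has excess at most $h+1\le2h$. Apart from the last piece, suppose that $k$ pieces are bad and $k'$ are not. The latter have excess less than $-h$, so
$$X(p,q)+\tfrac h2\|q-p\|\le\tfrac52h(k+1)-\tfrac12hk'.$$
If the left side exceeds $\lambda h$, then $k'\le5(k+1)$ and $k\ge2\lambda/5-1$.

Cover space by a lattice of unit balls. Given $k$, there are at most $C^{k+1}$ choices for the balls in which the pieces start and for the set of bad pieces. The bad pieces use disjoint sets of points. By the BK inequality, each choice has probability at most $\ep_0^k$. Summing over $k$ ends the proof.
\end{proof}

\end{document}
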